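\documentclass[10pt]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\lambda}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\state}[2]{\par\medskip\noindent\textbf{#1.} {\itshape #2}\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\done}{\hfill$\square$\par\medskip}

\begin{document}

\title{SOLITON RESOLUTION AND FACTORIZED COLLISIONS FOR ALL FINITE ENERGY SOLUTIONS OF THE COUPLED HIGHER ORDER NONLINEAR SCHR\"ODINGER EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every $H^1$ solution of the $n$-component coupled higher order nonlinear Schr\"odinger equation is shown to separate into solitons and clusters of solitons, with a remainder that tends to zero uniformly. No weighted decay and no spectral condition is assumed. The changes of polarization, position and phase are computed, apart from one degenerate case. They factorize into pairwise exchanges which include the radiation and obey the Yang--Baxter relation.
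\end{abstract}

\maketitle

\section{Introduction}

The coupled higher order nonlinear Schr\"odinger (CHNLS) equation is an integrable model for short optical pulses with several components. Its solitons carry a polarization, and a collision can move energy from one component to another, as it does in the Manakov model \cite{Man}. Borah, Ghosh and Nandy \cite{BGN} computed this effect for the two-soliton solution with $n$ components. From a plot of a three-soliton solution they observed that the interaction is pairwise, and they anticipated a Yang--Baxter relation. For pure multisolitons of the Manakov model both properties have since been proved \cite{Tsu,APT,CZ}, and they are explained by refactorization of rational matrix functions \cite{Ves,COP}.

A general pulse also contains radiation. Its resolution into solitons has been obtained by steepest descent for the scalar NLS, modified KdV and Hirota equations \cite{BJM,CL,YTL}, and for NLS with finitely many multiple eigenvalues \cite{WCF}. The closest work to ours is that of Huang, Ling and Su \cite{HLS}, where further multi-component results are cited. For the two-component Manakov model they find the asymptotics, with a rate, and the asymptotic polarizations. They assume data in the weighted space $H^{1,1}$, finitely many simple eigenvalues and no spectral singularities. They also note that with radiation the collision no longer factorizes as it does for pure solitons. All these resolution theorems need weighted decay and a spectral hypothesis. The latter can fail even for Schwartz data \cite{Zhou}, and then only special cases have been treated \cite{Kam}. Results without weights exist for the Benjamin--Ono equation, see for instance \cite{BKV}, but its Lax operator is self-adjoint.

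In this paper we prove soliton resolution in the uniform norm for \emph{every} initial pulse in $H^1(\R;\C^n)$. There may be infinitely many eigenvalues, with any multiplicities and with equal velocities. Spectral singularities are allowed, and so is a singular inner factor in the scattering coefficient. To our knowledge this is new even for the scalar focusing NLS and modified KdV equations, which are special cases. We also find the collision law, and show that it does factorize once the radiation is counted among the colliding objects. The proof uses no Riemann--Hilbert asymptotics. We classify limits of the Jost functions with the maximum principle. The strategy of classifying limits is in the spirit of \cite{MM,Rem}, and the Hardy space view of focusing Jost functions is familiar from the $SU(2)$ nonlinear Fourier transform \cite{Tsai}.

Section \ref{s2} introduces the equation, its scattering data and its multisoliton solutions. Section \ref{s3} extends the two-soliton collision rule to packets of solitons and radiation. The resolution theorem is proved in section \ref{s4}. Section \ref{s5} treats three or more packets and the Yang--Baxter relation, and section \ref{s6} concludes.

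\section{CHNLS equation and multisoliton solutions}\label{s2}

For $q(z,t)\in\C^n$ and real $(\alpha,\varepsilon)\ne(0,0)$ we consider
\begin{equation}\label{eq}
q_z+i\alpha\,(q_{tt}+2|q|^2q)+\varepsilon\,\big(q_{ttt}+3|q|^2q_t+3(q^\dagger q_t)q\big)=0,\qquad q(0,\cdot)=q_0\in H^1 .
\end{equation}
The CHNLS equation is $\alpha=1$, the coupled complex modified KdV equation is $\alpha=0$, and the Manakov model is $\varepsilon=0$.

We take the standard Cauchy theory as known. Equation (\ref{eq}) is locally well posed in $H^1$, with persistence of regularity. For $\varepsilon=0$ this holds because $H^1$ is an algebra. For $\varepsilon\neq0$ a gauge transformation removes $\alpha$, and the contraction argument of \cite{KPV}, which estimates products $u_1u_2\partial_tu_3$, applies componentwise. Conservation of $\int|q|^2$ and $\int(|q_t|^2-|q|^4)$ makes the solution global. We use only two consequences: $q(z,\cdot)$ is bounded in $H^1$, and there are solutions in $C(\R;H^\infty)$ which converge to $q$ in $L^2$ at each $z$.

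Write the identity matrix of size $n+1$ as $[e_0,J]$, where $e_0$ is its first column. Put $\sigma=e_0e_0^\dagger-JJ^\dagger$ and $Q=Jqe_0^\dagger-e_0q^\dagger J^\dagger$. Then (\ref{eq}) is the compatibility condition of $\Psi_t=U\Psi$, $\Psi_z=V\Psi$, where
\[
U=-i\la\sigma+Q,\qquad V=(\alpha+2\varepsilon\la)\big(2\la U+i\sigma(Q_t-Q^2)\big)+\varepsilon\big([Q_t,Q]-Q_{tt}+2Q^3\big).
\]
For $\la=\xi+i\eta$ and a point $P=(z,t)$ we set
\[
\omega=2\alpha\la^2+4\varepsilon\la^3,\qquad \theta(P)=\la t+\omega z,\qquad v(\la)=-4\alpha\xi-4\varepsilon(3\xi^2-\eta^2).
\]
Thus $\im\theta=\eta\,(t-vz)$, and $v=-\omega'$ on $\R$. We call $v$ the velocity; it is a value of $dt/dz$. Unless stated otherwise, $\la$ lies in the upper half plane $\C_+$. Matrix norms are operator norms, and a contraction is a matrix function of norm at most one.

\textit{Jost functions.} Fix $z$. Let $\Phi(t,s)$ be the propagator of $\Psi_t=U\Psi$ and put $G(t,s)=e^{i\la|t-s|}\Phi(t,s)$. Since $Q^\dagger=-Q$, the length $|G(t,s)x|$ does not increase as $t$ moves away from $s$. So $\|G\|\le1$. For $t\ge s$ the column $\psi=G(t,s)e_0$ satisfies
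\begin{equation}\label{volt}
e_0^\dagger\psi_t=-q^\dagger J^\dagger\psi,\qquad J^\dagger\psi(t)=\int_s^te^{2i\la(t-r)}q(r)\,e_0^\dagger\psi(r)\,dr .
\end{equation}
Young's inequality, and the same argument with the two blocks interchanged, give
\begin{equation}\label{young}
|e_0^\dagger G(t,s)e_0-1|,\quad\|J^\dagger G(s,t)J-I\|\ \le\ \frac1{2\eta}\int_s^t|q|^2\qquad(s\le t).
\end{equation}
For a unit vector $x$, both $|Gx-x|^2$ and $|x^\dagger G-x^\dagger|^2$ are at most $2|1-x^\dagger Gx|$. Hence the limits
\[
m(t)=\lim_{s\to-\infty}G(t,s)e_0,\quad \ell(t)=\lim_{s\to+\infty}e_0^\dagger G(s,t),\quad N(t)=\lim_{s\to+\infty}G(t,s)J,\quad M(t)=\lim_{s\to-\infty}J^\dagger G(s,t)
\]
exist. They are analytic contractions in $\C_+$ and depend continuously on $q(z,\cdot)\in L^2$. Moreover $(m,M)\to(e_0,J^\dagger)$ as $t\to-\infty$ and $(\ell,N)\to(e_0^\dagger,J)$ as $t\to+\infty$. In particular $m$ and $\ell$ never vanish.

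The scattering coefficients $a=\ell m$ and $A=MN$ do not depend on $t$. By (\ref{young}), each of $a$, $e_0^\dagger m$, $\ell e_0$, $A$, $J^\dagger N$, $MJ$ is within $\|q_0\|_2^2/2\eta$ of the identity. Since $G(s,t)G(t,s)$ is scalar, and by Liouville's formula for $\det\Phi$,
\begin{equation}\label{alg}
\ell N=0,\qquad Mm=0,\qquad \det[x,N]=\ell x\quad(x\in\C^{n+1}).
\end{equation}
Taking $x=e_0$ and $t\to-\infty$ gives $\det A=a$, so that $\|A^{-1}\|\le1/|a|$. By (\ref{alg}) and the Cauchy--Binet formula, $|\ell|$ is the product of the singular values of the contraction $N$. Therefore
\begin{equation}\label{cb}
|\ell|\,|x|\le|Nx|\qquad(x\in\C^n).
\end{equation}
The $H^1$ bound makes $q$ uniformly bounded and $\frac12$-H\"older in $t$. So (\ref{volt}) and (\ref{young}) recover the field, uniformly in $P$:
\begin{equation}\label{rec}
|q(P)-2yJ^\dagger m(P;iy)|\le Cy^{-1/2}\qquad(y\ge1).
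\end{equation}

\textit{Divisors.} We recall the canonical factorization \cite{Gar}. If $f\not\equiv0$ is analytic in $\C_+$ and $|f|\le1$, then
\[
-\log|f(\la)|=\sum_{f(\zeta)=0}\log\Big|\frac{\la-\bar\zeta}{\la-\zeta}\Big|+\int_\R\frac{\eta\,d\mu_f(s)}{|\la-s|^2}+\beta_f\eta .
\]
Here $\beta_f\ge0$, and $\mu_f$ is the local weak limit of $-\pi^{-1}\log|f(\xi+i\eta)|\,d\xi$ as $\eta\downarrow0$. The \emph{divisor} $\nu_f$ is the measure on $\overline{\C}_+$ formed by $\mu_f$ and the zeros, counted with multiplicity. Divisors add under multiplication. If $\beta_g=0$, then $|f|\le|g|$ if and only if $\nu_f\ge\nu_g$.

Let $\cC_n$ be the class of analytic $n\times n$ contractions on $\C_+$ with $F(iy)=I+O(1/y)$ as $y\to\infty$. Then $A\in\cC_n$ and $a\in\cC_1$. Let $\la_j=\xi_j+i\eta_j$ be the distinct zeros of $a$ (the eigenvalues), $d_j$ their multiplicities, and $\mu=\mu_a$. Fatou's lemma along $\la=iy$ gives
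\begin{equation}\label{can}
a=\prod_j\Big(\frac{\la-\la_j}{\la-\bar\la_j}\Big)^{d_j}\exp\Big(i\int\frac{d\mu(s)}{s-\la}\Big),\qquad 2\sum_jd_j\eta_j+\mu(\R)\le\tfrac12\|q_0\|_2^2 .
\end{equation}
Integrating term by term we find
\begin{equation}\label{area}
\int_\R\log\frac1{|a(\xi+i\eta)|}\,d\xi\le\frac\pi2\|q_0\|_2^2\qquad(\eta>0).
\end{equation}
Every $f\in\cC_1$ has a representation of the form (\ref{can}). For a Borel set $\Omega\subset\overline{\C}_+$ we write $f_\Omega\in\cC_1$ for the function obtained by restricting the divisor to $\Omega$.

\state{Lemma 1}{$A$ and $a$ do not depend on $z$. For any points $P,P_0$, with $\phi=\theta(P)-\theta(P_0)$, the matrix
\begin{equation}\label{prop}
\Psi(P,P_0)=e^{-i\phi}\,m(P)\,a^{-1}\ell(P_0)+e^{i\phi}\,N(P)A^{-1}M(P_0)
\end{equation}
extends to an entire function of $\la$ which is unitary on $\R$.}

\pf First let $q\in C(\R;H^\infty)$. Compatibility gives $\partial_zG(t,s)=V(t)G-GV(s)$, and $V(s)\to-i\omega\sigma$ as $|s|\to\infty$. So $e^{-i\theta}m$ and $e^{i\theta}N$ solve both Lax equations, while $e^{i\theta}\ell$ and $e^{-i\theta}M$ solve the adjoint equations. Hence $a$ and $A$ are conserved. By (\ref{alg}),
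\begin{equation}\label{compl}
ma^{-1}\ell+NA^{-1}M=I .
\end{equation}
Thus (\ref{prop}) is the joint solution of the Lax equations equal to $I$ at $P_0$, which is entire. As $U$ and $V$ are skew-Hermitian for real $\la$, we have $\Psi(P,P_0;\bar\la)^\dagger=\Psi(P,P_0;\la)^{-1}=\Psi(P_0,P;\la)$. It follows that
\[
\log\|\Psi\|\le|\phi|+\log\big(2/|a(\xi+i|\eta|)|\big)\qquad(\eta\ne0).
\]
The left side is subharmonic in $\C$. Averaging over unit discs and using (\ref{area}), we bound $\Psi$ on compact sets in terms of $P$, $P_0$ and $\|q_0\|_2$ alone. The general case follows by approximation and Montel's theorem. \done

\textit{Norming jets.} A \emph{jet} at $\la_j$ is an analytic germ modulo $(\la-\la_j)^{d_j}$. At $P_0=(0,0)$ choose $x$ with $\ell(\la_j)x\ne0$. By (\ref{alg}) we can write $m=\beta x+N\gamma_j$ near $\la_j$, with $\gamma_j$ analytic and $\beta=a/\ell x$. Applying the entire matrix (\ref{prop}) we obtain, at every $P$,
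\begin{equation}\label{norm}
m=e^{2i\theta}N\gamma_j+O\big((\la-\la_j)^{d_j}\big),\qquad\gamma_j(\la_j)\neq0 .
\end{equation}
The $\C^n$-valued jet $\gamma_j$ is unique by (\ref{cb}). For $d_j=1$ it is the usual norming vector.

\textit{Clusters.} Fix $c\in\R$, and let $B_c$ be the part of the product in (\ref{can}) with $v(\la_j)=c$. These eigenvalues form a bounded set, because the $\eta_j$ are bounded. Given jets $g_j$ with $g_j(\la_j)\ne0$, put $w_j=e_0-e^{2i\theta}Jg_j$. List the zeros of $B_c$ with repetition as $\zeta_1,\zeta_2,\dots$, and define
\begin{equation}\label{dress}
D_0=I,\qquad D_r=\Big(I-\frac{\zeta_r-\bar\zeta_r}{\la-\bar\zeta_r}\,\Pi_r\Big)D_{r-1}.
\end{equation}
If $\zeta_r=\la_j$ has occurred $s$ times before, $\Pi_r$ is the orthogonal projector onto the value of $(\la-\la_j)^{-s}D_{r-1}w_j$ at $\la_j$. This value exists by induction. It is nonzero because $\det D_{r-1}$ vanishes there to order exactly $s$. By (\ref{can}), $D_r$ converges to a contraction $D$ with
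\begin{equation}\label{Dprop}
\det D=B_c,\qquad Dw_j=O\big((\la-\la_j)^{d_j}\big).
\end{equation}
The \emph{cluster} with velocity $c$ and jets $g_j$ is
\begin{equation}\label{clus}
q_c=-4\sum_r(\im\zeta_r)\,J^\dagger\Pi_re_0,\qquad |q_c|\le2\sum_{v(\la_j)=c}d_j\eta_j .
\end{equation}
Outside a fixed disc $D$ is analytic and bounded, uniformly in $P$ and in the jets. Hence, with the same uniformity,
\begin{equation}\label{recD}
D(iy)=I+O(1/y),\qquad 2yJ^\dagger D(iy)e_0=q_c+O(1/y).
\end{equation}
For a finite list, (\ref{dress}) is the dressing method \cite{ZS} and $q_c$ is a multisoliton solution of (\ref{eq}). For an infinite list, the equation $\partial_tD_r=U_rD_r+i\la D_r\sigma$ on a large circle gives, by induction, uniform convergence of all $t$-derivatives. So $q_c$ is again a solution. One simple eigenvalue gives the soliton
\begin{equation}\label{one}
q_c=2\eta_j\,\frac{g_j}{|g_j|}\,\frac{e^{2i\operatorname{Re}\theta(\la_j)}}{\cosh\big(2\eta_j(t-cz)-\log|g_j|\big)} .
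\end{equation}

For large $z$ put $\tau(z)=(\log z)^{3/2}$, and call $|t-cz|<\tau(z)$ the \emph{window} of velocity $c$. If $u=\pm(t-v(\la_j)z)>0$, the $s$-th $\la$-derivative of $e^{\pm2i\theta}$ at $\la_j$ is $O((z+u)^se^{-2\eta_ju})$. Therefore
\begin{equation}\label{jet}
\text{the jet of }e^{\pm2i\theta}\text{ at }\la_j\text{ tends to }0\text{ as }z\to+\infty\text{ with }\pm(t-v(\la_j)z)\ge\tau(z).
\end{equation}
Each $\Pi_r$ depends continuously on finitely many jets $w_j$, and is unchanged when these are multiplied by nonvanishing scalar germs. It commutes with $\sigma$ if all $w_j=e_0$, or if all $e_0^\dagger w_j=0$. So (\ref{jet}) and dominated convergence give
\begin{equation}\label{out}
\sup_{|t-cz|\ge\tau(z)}|q_c(z,t)|\to0\qquad(z\to+\infty).
\end{equation}
The same argument applies if each $g_j$ varies with $z$ in a compact set of jets with $g_j(\la_j)\neq0$.

\section{Two-packet interaction}\label{s3}

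Collisions will be described by reordering factors of $A$. The next lemma belongs to Potapov's multiplicative theory of contractions \cite{Pot}. We include a proof in the form we need.

\state{Lemma 2}{Let $F\in\cC_n$, $f=\det F$, and let $\Omega\subset\overline\C_+$ be a Borel set. There is exactly one factorization $F=F_1F_2$ in $\cC_n$ with $\det F_2=f_\Omega$. We denote this right factor by $F_\Omega$.}

\pf Suppose $F_1F_2=\tilde F_1\tilde F_2$ are two such factorizations, and let $K=\tilde F_1^{-1}F_1=\tilde F_2F_2^{-1}$. Both $f_{\Omega^c}K$ and $f_\Omega K$ are analytic contractions. The divisors of $f_{\Omega^c}$ and $f_\Omega$ are mutually singular. Hence $x^\dagger Kx'$ is analytic and bounded by one for all unit vectors $x,x'$. The same holds for $K^{-1}$. So $K$ is analytic and unitary, hence constant, and $K(i\infty)=I$.

For existence we use two classical theorems \cite{RR}, and ignore unimodular constants until the last step. The Wiener--Masani theorem says that a bounded positive matrix weight with integrable $\log\det$ equals $O^\dagger O$, where $O$ is bounded and analytic and $\det O$ is outer. Apply it to the weight equal to $F^\dagger F$ on $\R\cap\Omega$ and to $I$ on the rest of $\R$. Then $F_0=FO^{-1}$ is in the Smirnov class with boundary norm at most one, so it is a contraction. Its determinant is $f_{\Omega^c}h$, where $h$ is the inner part of $f_\Omega$.

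By the Beurling--Lax theorem for row-valued $H^2$, the closure of the invariant subspace $H^2F_0+hH^2$ is $H^2\Theta$ for a square inner $\Theta$. Thus $F_0=F_1\Theta$ and $hI=\Theta_1\Theta$, with analytic contractions $F_1,\Theta_1$. Since $\det\Theta$ divides both $f_{\Omega^c}h$ and $h^n$, it divides $h$. Conversely, $\Theta/(\la+i)$ is an $H^2$ limit of matrices $XF_0+hY$. Their determinants lie in the closed subspace $hH^{2/n}$ of $H^{2/n}$, so $h$ divides $\det\Theta$. Hence $F_2=\Theta O$ has determinant $f_\Omega$, and $F=F_1F_2$.

The singular values of $F_2(iy)$ are $1-O(1/y)$. The Schwarz--Pick inequality $\|dF_2/d\la\|\le\|I-F_2^\dagger F_2\|/2\eta$ then shows that $F_2(iy)$ is within $O(1/y)$ of a constant unitary matrix. Moving this constant into $F_1$ puts both factors in $\cC_n$. \done

A \emph{packet} is a pair $(F,g)$, where $F\in\cC_n$ and $g$ assigns to each zero of $\det F$ a $\C^n$-valued jet with nonzero value. It may contain solitons, radiation or both. Two packets are \emph{disjoint} if the divisors of their determinants are mutually singular. For disjoint packets, listed in order of increasing $t$, we define the \emph{exchange} $\big((F_1,g_1),(F_2,g_2)\big)\mapsto\big((F_2',g_2'),(F_1',g_1')\big)$ by
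\begin{equation}\label{R}
F_1F_2=F_2'F_1',\qquad\det F_i'=\det F_i,\qquad g_1'=\frac{F_2^{-1}g_1}{\det F_2},\qquad g_2'=(\det F_1)\,F_1'g_2 .
\end{equation}
It is well defined by Lemma 2.

For two solitons (\ref{one}) take $p_i=g_i/|g_i|$ and $F_i=I-(\la_i-\bar\la_i)(\la-\bar\la_i)^{-1}p_ip_i^\dagger$. Then
\[
g_1'=\frac{\la_1-\bar\la_2}{\la_1-\la_2}\Big(g_1+\frac{\la_2-\bar\la_2}{\la_1-\la_2}\,(p_2^\dagger g_1)\,p_2\Big).
\]
This is the known shape changing collision \cite{Man,BGN}. The polarization is preserved exactly when $p_1$ and $p_2$ are parallel or orthogonal. The next two sections show that (\ref{R}) governs a general pulse as well.

\section{Soliton interactions in an arbitrary pulse}\label{s4}

For $c\in\R$ let $Z_c=\{\xi\in\R:v(\xi)=c\}$. This set has at most two points.

\state{Theorem 1}{Let $q_0\in H^1(\R;\C^n)$ be arbitrary. Then
\begin{equation}\label{main}
\lim_{z\to\pm\infty}\ \sup_{t\in\R}\Big|q(z,t)-\sum_cq_c^\pm(z,t)\Big|=0 .
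\end{equation}
The sum runs over the distinct velocities of the eigenvalues and converges absolutely and uniformly. Each $q_c^\pm$ is a cluster (\ref{clus}) formed from all eigenvalues of velocity $c$, with their multiplicities. If $\mu(Z_c)=0$, its jets are independent of $z$ and equal
\begin{equation}\label{law}
g_j^+=\frac{A_{\{v>c\}}\,\gamma_j}{a_{\{v<c\}}},\qquad g_j^-=\frac{A_{\{v<c\}}\,\gamma_j}{a_{\{v>c\}}} .
\end{equation}
If $\mu(Z_c)>0$, each jet of that cluster may depend on $z$, within a compact set of jets with nonzero value.}

In particular, a pulse without eigenvalues tends to zero uniformly. A simple eigenvalue which is alone at its velocity emerges as the soliton (\ref{one}). When $\mu(Z_c)=0$, the whole change of polarization, position and phase is
\begin{equation}\label{trans}
g_j^+=\frac{a_{\{v>c\}}}{a_{\{v<c\}}}\;A_{\{v>c\}}\,A_{\{v<c\}}^{-1}\;g_j^- .
\end{equation}
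The case $\mu(Z_c)>0$ requires a factor $\exp(i\kappa/(\xi_0-\la))$ in $a$, at a point $\xi_0$ whose velocity is exactly that of an eigenvalue. A real zero of finite order does not produce such a factor.

It suffices to treat $z\to+\infty$, since reversing $z$ changes the signs of $\alpha$, $\varepsilon$ and $v$. Consider points $P_k=(z_k,t_k)$ with $z_k\to+\infty$ and $t_k/z_k\to c\in[-\infty,\infty]$. We pass to subsequences freely. By Montel's theorem we may assume that the Jost functions at $P_k$ converge, locally uniformly in $\C_+$, to $m_*,\ell_*,N_*,M_*$. The relations $\ell m=a$, $MN=A$, (\ref{alg}), (\ref{cb}) and the bounds at $i\infty$ pass to the limit. We first show that the slower part of the spectrum divides $m_*$ and the faster part divides $\ell_*$.

\state{Lemma 3}{We have $|m_*|\le|a_{\{v<c\}}|$ and $|\ell_*|\le|a_{\{v>c\}}|$ in $\C_+$. If $c$ is finite and $t_k-cz_k\ge\tau(z_k)$, the first bound holds with the extra factor $|B_c|$. If $t_k-cz_k\le-\tau(z_k)$, the second one does.}

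\pf By (\ref{norm}) and (\ref{jet}), $m_*$ vanishes to order $d_j$ at each eigenvalue for which $t_k-v(\la_j)z_k\ge\tau(z_k)$ for large $k$. If instead $t_k-v(\la_j)z_k\le-\tau(z_k)$, then $N_*\gamma_j$ vanishes to that order, and so does $\ell_*$ by (\ref{cb}). This accounts for all the zeros in the statement.

Now let $\xi_0\in\R$ with $v(\xi_0)<c$. Choose $\rho$ so that $v<c$ on the closed disc of radius $3\rho$ about $\xi_0$. Fix $P_0=(0,t_0)$, put $\phi_k=\theta(P_k)-\la t_0$, and consider
\[
H_k=e^{i\phi_k}\Psi(P_k,P_0)=m(P_k)\,a^{-1}\ell(P_0)+e^{2i\phi_k}N(P_k)A^{-1}M(P_0).
\]
In the upper half of the disc, $\im\phi_k=\eta(t_k-t_0-vz_k)$ is positive for large $k$ and tends to $+\infty$. So $\|H_k\|\le2/|a|$ there. By Lemma 1, $H_k$ is entire and unitary on $\R$. Let $u_k=\log^+\|H_k\|$ in the upper half of the disc and $u_k=0$ in the lower half. This function is continuous and subharmonic.

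Averaging over discs of radius $\rho$ and using (\ref{area}) gives $u_k\le C$ for $|\la-\xi_0|\le2\rho$. Since $u_k$ vanishes on $\R$, comparison with the harmonic measure of the semicircle gives $u_k\le C'\eta$ on the upper half disc of radius $\rho$. The constant $C'$ depends neither on $k$ nor on $t_0$. Let $k\to\infty$, and then $t_0\to+\infty$, so that $\ell(P_0)\to e_0^\dagger$. We obtain
\[
|m_*|\le|a|\,e^{C'\eta}\qquad\text{near }\xi_0 .
\]
Hence $\mu_f\ge\mu$ near $\xi_0$ for every $f=x^\dagger m_*\not\equiv0$ with $|x|=1$. Together with the zeros found above, this gives the required inequality of divisors, and so the bound for $m_*$.

If $v(\xi_0)>c$, apply the same argument to $e^{-i\phi_k}\Psi(P_0,P_k)$ and let $t_0\to-\infty$. This gives the bound for $\ell_*$. \done

Lemma 3 misses a possible atom of $\mu$ at a point $\xi_0\in Z_c$. Put $S_\kappa=\exp(i\kappa/(\xi_0-\la))$. For a scalar analytic contraction $f$ let $\ord f=\mu_f(\{\xi_0\})$, with $\ord0=\infty$. This is the largest $\kappa$ for which $f/S_\kappa$ is bounded near $\xi_0$, and then $|f|\le|S_\kappa|$ throughout $\C_+$. The order of a matrix is the least order of its entries.

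\state{Lemma 4}{Let $c$ be finite, $\xi_0\in Z_c$ and $\kappa=\mu(\{\xi_0\})>0$. Let $P_k'=(z_k,t_k+\Delta_k)$, where either $\Delta_k=0$, or $t_k=cz_k-\tau(z_k)$ and $\Delta_k=2\tau(z_k)$. If primes denote limits along $P'_k$, then $\ord m_*+\ord\ell_*'\ge\kappa$.}

\pf We eliminate the exponential with a Wronskian, as in the proof of the Mason--Stothers theorem \cite{Sto}. Let $P_0=(0,0)$, $S=S_\kappa$, $\theta=\theta(P_k)$ and $X=(\adj A)M(P_0)$. Let $f_1,h_1$ be corresponding entries of $m(P_k)\ell(P_0)$ and $N(P_k)X$. Let $f_2,h$ be corresponding entries of $m(P'_k)\ell(P_0)$ and $N(P'_k)X$, and put $h_2=e^{2i\la\Delta_k}h$. All these functions are bounded by one. By Lemma 1, $\Gamma_i=f_i+e^{2i\theta}h_i$ is $a$ times an entire function. With a dot for $d/d\la$, put
\begin{equation}\label{wr}
W=h_1\dot f_2-f_1\dot h_2-2i\dot\theta f_1h_2=h_1\dot\Gamma_2-(\dot h_2+2i\dot\theta h_2)\,\Gamma_1 .
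\end{equation}

Consider the disc $\mathcal D=\{|\la-\xi_0|^2<\eta\}$. On its boundary $|S|=e^{-\kappa}$, except at $\xi_0$. Inside, the derivative of an analytic contraction on $\C_+$ is at most $1/\eta\le|\la-\xi_0|^{-2}$. The first expression in (\ref{wr}) therefore gives $|\la-\xi_0|^2|W|\le Cz_k$ in $\mathcal D$. Since $a/S$ is a contraction, we also have $|\dot a|\le(1+\kappa)|S|\,|\la-\xi_0|^{-2}$ there. The second expression then shows that $(\la-\xi_0)^2W/S$ is bounded in $\mathcal D$ for each $k$. By the maximum principle for bounded functions,
\begin{equation}\label{Wb}
|W|\le Cz_k\,|S|\,|\la-\xi_0|^{-2}\quad\text{in }\mathcal D,
\end{equation}
with $C$ independent of $k$.

Put $r=\kappa/\log z_k+|t_k/z_k-c|^{1/3}$. In both cases of the lemma, $r\to0$ and $r^2\Delta_k\to0$. On the upper semicircle $|\la-\xi_0|=r$ we have $|S|\ge e^{-\kappa/r}\ge1/z_k$. We also have
\[
\dot\theta/z_k=(t_k/z_k-c)+\omega'(\la)-\omega'(\xi_0).
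\]
The first term is at most $r^3$ in modulus, and $\omega'$ has degree one or two. So $|\dot\theta|\ge z_kr^2/C$ on the semicircle for large $k$. Now (\ref{wr}) and (\ref{Wb}) give $|f_1h_2|\le Cr^{-4}|S|$ on the part of the semicircle inside $\mathcal D$. On the remaining part this bound is trivial, since $|S|\ge e^{-\kappa}$.

Thus $|f_1h/S|\le Cr^{-4}e^{2r\Delta_k}$ on the semicircle. In the part of $\C_+$ outside it, $f_1h/S$ is bounded, and its upper limit in modulus at real points is at most one. Seen from a fixed $\la$, the semicircle has harmonic measure $O(r)$. Hence
\[
\log|f_1h/S|(\la)\le O\big(r\log(1/r)+r^2\Delta_k\big)\to0 .
\]
The entries were arbitrary, so $\ord m_*+\ord\ell(P_0)+\ord(N_*'X)\ge\kappa$. By (\ref{cb}), $\ord(N'_*X)\le\ord\ell'_*+\ord X$.

It remains to show that $\ell(P_0)$ and $X$ have order zero. The order of $\ell(0,t)$ does not depend on $t$, because $G$ is entire and invertible. It is zero because $\ell(0,t)e_0\to1$ as $t\to+\infty$. Likewise $\ord m(P_0)=0$. By (\ref{compl}), $N(P_0)X=aI-m(P_0)\ell(P_0)$. This has order zero since $\ord a>0$, and so $\ord X=0$. \done

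\noindent\textit{Proof of Theorem 1.} \textit{(i) Outside the window.} Suppose that $c$ is infinite, or that $|t_k-cz_k|\ge\tau(z_k)$ with a fixed sign. By Lemma 4 with $\Delta_k=0$, each atom on $Z_c$ can be split into two parts not exceeding $\ord m_*$ and $\ord\ell_*$. With Lemma 3 this gives a factorization $a=b\tilde b$ in $\cC_1$ such that $|m_*|\le|b|$ and $|\ell_*|\le|\tilde b|$. The analytic contractions $\ell_*/\tilde b$ and $m_*/b$ have product one. So they have norm one everywhere and are constant. Their limits at $i\infty$ give
\begin{equation}\label{gap}
m_*=b\,e_0,\qquad\ell_*=\tilde b\,e_0^\dagger .
\end{equation}
By (\ref{rec}), $q(P_k)\to0$.

\textit{(ii) The ends of a window.} Fix a finite $c$ and put $t^\pm=cz\pm\tau(z)$. Take limits along any sequence $z_k\to\infty$. By (i), $m(t^-)\to be_0$ and $\ell(t^+)\to\tilde be_0^\dagger$, where now
\[
b=a_{\{v<c\}}S^-,\qquad\tilde b=a_{\{v>c\}}S^+,
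\]
and the divisors of $S^\pm\in\cC_1$ lie on $Z_c$. The identity $a=\ell(t^+)G(t^+,t^-)m(t^-)$ gives $|a|\le|b\tilde b|$. So the divisor of $S^-S^+$ is at most $\mu$ on $Z_c$. The second case of Lemma 4 gives the opposite inequality. By (\ref{alg}), $N(t^+)\to JF$ with $F\in\cC_n$ and $\det F=\tilde b$. We conclude that
\begin{equation}\label{ends}
a=b\,B_c\det F,\qquad A=\big(\lim M(t^+)J\big)\,F .
\end{equation}

Let $\mathcal K_c$ be the set of all limits $(b,F)$ of the pair $(e_0^\dagger m(t^-),J^\dagger N(t^+))$ as $z\to\infty$. It is compact in a metric for locally uniform convergence, and the distance of the pair from $\mathcal K_c$ tends to zero. Let $(b_z,F_z)$ be a nearest point of $\mathcal K_c$. We define $q_c^+$ to be the cluster with jets
\[
g_j=F_z\gamma_j/b_z .
\]
By (\ref{ends}), $b$ and $\det F$ do not vanish at the zeros of $B_c$. So each $g_j$ stays in a compact set of jets with nonzero value. If $\mu(Z_c)=0$, then $S^\pm=1$, and Lemma 2 shows that $\mathcal K_c$ is the single point $(a_{\{v<c\}},A_{\{v>c\}})$. This is (\ref{law}).

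\textit{(iii) Inside the window.} Suppose that $|t_k-cz_k|<\tau(z_k)$ and $(b_{z_k},F_{z_k})\to(b,F)$. Put
\[
\chi_k=\big[\,m(P_k)/b_{z_k},\ N(P_k)F_{z_k}^{-1}\big],\qquad\chi=\big[\,m_*/b,\ N_*F^{-1}\big].
\]
Both have determinant $B_c$, by (\ref{alg}) and (\ref{ends}). Since $m(t_k)=G(t_k,t^-)m(t^-)$ and $N(t_k)=G(t_k,t^+)N(t^+)$, step (ii) gives
\[
\chi=\lim\big[\,G(t_k,t^-)e_0,\ G(t_k,t^+)J\,\big].
\]
So $\chi$ is analytic, its columns have length at most one, and $\chi(i\infty)=I$ by (\ref{young}). Almost everywhere on $\R$ we have $|\det\chi|=1$. Equality in Hadamard's inequality makes $\chi$ unitary there. Hence $\chi$ is a contraction in $\C_+$.

Let $D^{(k)}$ be the dressing matrix of $q_c^+$ at $P_k$, and assume $D^{(k)}\to D_*$. If no eigenvalue has velocity $c$, take $D^{(k)}=I$ and $q_c^+=0$. Let $\la_j$ be a zero of $B_c$. By (\ref{norm}) and (\ref{Dprop}), both $\chi_kw_j$ and $D^{(k)}w_j$ vanish there to order $d_j$. Thus near $\la_j$
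\[
\chi_k[w_j,J]=Y_1\operatorname{diag}\big((\la-\la_j)^{d_j},I\big),\qquad D^{(k)}[w_j,J]=Y_2\operatorname{diag}\big((\la-\la_j)^{d_j},I\big),
\]
with $Y_1,Y_2$ analytic. Taking determinants shows that $Y_2(\la_j)$ is invertible. So $\chi_k(D^{(k)})^{-1}$ is analytic on any disc in $\C_+$ about $\la_j$ which contains no other eigenvalue. By Cauchy's formula, so is its limit
\[
\chi D_*^{-1}=\chi\,(\adj D_*)/B_c .
\]
This is a contraction divided by a Blaschke product, and it is analytic in $\C_+$. It is therefore a contraction. Its determinant is one, so it is unitary, hence constant, hence $I$. We have shown that $m_*=bD_*e_0$. Now (\ref{rec}), (\ref{recD}) and $b(iy)=1+O(1/y)$ give
\[
\limsup_{k\to\infty}|q(P_k)-q_c^+(P_k)|\le Cy^{-1/2}
\]
for all large $y$. So the difference tends to zero.

\textit{(iv) Uniformity.} The series in (\ref{main}) converges absolutely and uniformly, by (\ref{can}) and (\ref{clus}). Suppose (\ref{main}) fails. Then the difference stays away from zero along some $P_k$ with $z_k\to\infty$ and $t_k/z_k\to c\in[-\infty,\infty]$. For each $c'\ne c$ these points eventually lie outside the window of velocity $c'$. By (\ref{out}) and dominated convergence, $\sum_{c'\ne c}q_{c'}^+(P_k)\to0$. Along a subsequence, either (i) or (iii) applies. In the first case $q(P_k)\to0$, and the term $q_c^+(P_k)$, if present, tends to zero by (\ref{out}). In the second case $q(P_k)-q_c^+(P_k)\to0$. Both contradict the choice of $P_k$. \done

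\section{Three-packet and higher interactions}\label{s5}

Consider an ordered list of pairwise disjoint packets $(F_1,g_1),\dots,(F_r,g_r)$. Its \emph{total} is the packet $(F,\gamma)$ given by
\begin{equation}\label{total}
F=F_1\cdots F_r,\qquad\gamma=\det(F_1\cdots F_{i-1})\,(F_{i+1}\cdots F_r)^{-1}g_i\quad\text{at the zeros of }\det F_i .
\end{equation}
By repeated use of Lemma 2, a total and an ordered Borel partition of its divisor determine exactly one list.

For a pulse $q_0$, divide the velocity axis into finitely many intervals, single points being allowed. Their preimages under $v$ partition $\overline\C_+$. The \emph{incoming list} is the list with total $(A,\gamma)$ in order of decreasing velocity. The \emph{outgoing list} has the same total in order of increasing velocity. Suppose that $\{c\}$ is one of the intervals and $\mu(Z_c)=0$. Comparing (\ref{total}) with (\ref{law}), we see that its packet carries the jets $g_j^-$ in the incoming list and $g_j^+$ in the outgoing list. By Theorem 1, the two lists therefore record the actual states of that cluster before and after the interaction.

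\state{Theorem 2}{Let $R_i$ be the exchange (\ref{R}) of the packets in places $i$ and $i+1$. The result of a sequence of exchanges depends only on the final order of the packets. In particular, any three pairwise disjoint packets satisfy the Yang--Baxter relation
\[
R_1R_2R_1=R_2R_1R_2 .
\]
For every $q_0\in H^1$, any sequence of exchanges which reverses the order takes the incoming list to the outgoing list.}

\pf It is enough to show that $R_i$ preserves the total. It preserves $F$ by definition. For the same reason it preserves $\gamma$ at the zeros of the packets which are not exchanged. Put $L=\det(F_1\cdots F_{i-1})$ and $K=F_{i+2}\cdots F_r$. For the exchanged packets, (\ref{R}) gives
\[
L(F_{i+1}K)^{-1}g_i=L(\det F_{i+1})K^{-1}g_i',\qquad L(\det F_i)K^{-1}g_{i+1}=L(F_i'K)^{-1}g_{i+1}' .
\]
The left sides are the values of $\gamma$ before the exchange, and the right sides are its values after it. \done

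This is consistent with the observation in \cite{HLS} quoted in the introduction. An exchange with a radiation packet alters the jet of a soliton, and in general it also alters the radiation factor. The pairwise description is complete when these factors are carried along with the solitons.

\section{Conclusion}\label{s6}

Every finite energy solution of the $n$-component CHNLS equation resolves into soliton clusters and a uniformly vanishing remainder, whatever its spectrum. The energy exchange among components, found in \cite{BGN} for two solitons, is given for a general pulse by (\ref{trans}). It comes from factoring the conserved matrix $A$ in two opposite orders, and it splits into pairwise exchanges which satisfy the Yang--Baxter relation.

The method gives no rate of convergence and no profile for the radiation. Steepest descent provides both for generic weighted data. When an atom of $\mu$ has exactly the velocity of a cluster, we have proved the resolution but have not decided whether the jets of that cluster converge.

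\end{document}
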